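\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\bE{\mathbf E}\def\bP{\mathbf P}\def\bH{\mathbf H}\def\bI{\mathbf I}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cP{\mathcal P}\def\cT{\mathcal T}
\def\dif{\mathrm d}\def\eps{\varepsilon}\def\id{\mathrm{id}}\def\sq{\mathrm{sq}}
\def\cor{\operatorname{cor}}\def\tv{\operatorname{tv}}\def\tO{\widetilde O}
\def\<{\langle}\def\>{\rangle}

\begin{document}
\title{Anomalous diffusion for SDEs with compressible distributional drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

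\begin{abstract}
We study the SDE
$$\dif X_t=\sqrt2\,\dif B_t+\lambda b(X_t)\dif t$$
in $\R^d$, $d\ge3$. Here $b$ is an isotropic Gaussian distribution, self-similar of order $\gamma-1$, whose gradient part carries a fraction $\wp\in(0,1)$ of the energy. Let $\theta=(1-2\wp)/(1-\wp)$. For small $\gamma>0$ and every $\lambda>0$ we prove, uniformly as the mollification of $b$ is removed, that $X$ travels a distance $t^{1/2+\theta\gamma/4+o(\gamma)}$ in a long time $t$. For the critical value $\gamma=0$ and small $\lambda$ we prove a quenched invariance principle for the mollified equation, with diffusivity proportional to $(\log t)^{\theta/2}$. In both cases superdiffusion turns into subdiffusion as $\wp$ crosses $1/2$. The proof is a renormalization of the resolvent and uses neither an invariant measure nor an energy estimate.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge3$, $\gamma\in[0,1)$ and $\wp\in[0,1]$, and let $b$ be the centered Gaussian $\R^d$-valued distribution with covariance
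\begin{equation}\label{cov}
\begin{gathered}
\E[b(x)\otimes b(0)]=\int_{\R^d}e^{ik\cdot x}\,\Sigma(k)\frac{|k|^{2-d-2\gamma}}{|\mathbb S^{d-1}|}\dif k,\\
\Sigma(k):=\frac{1-\wp}{d-1}\Big(I-\frac{k\otimes k}{|k|^2}\Big)+\wp\,\frac{k\otimes k}{|k|^2}.
\end{gathered}
\end{equation}
Up to a constant factor, these are all the stationary isotropic Gaussian fields that are self-similar of order $\gamma-1$. The field is divergence-free if $\wp=0$ and a gradient if $\wp=1$. It lies in the Bessel potential space $H^{-\alpha,p}_{loc}$ only for $\alpha>1-\gamma$, so the SDE with drift $\lambda b$ has to be approached through
\begin{equation}\label{SDE}
\dif X^n_t=\sqrt2\,\dif B_t+\lambda b_n(X^n_t)\dif t,\qquad b_n:=b*\varrho_n .
\end{equation}
Here $B$ is a Brownian motion independent of $b$, and $\varrho_n=n^d\varrho(n\,\cdot)$ for a smooth radial probability density $\varrho$ supported in the unit ball. We ask how far $X^n$ moves in time $t$, and we want an answer that survives as $n\to\infty$.

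For a drift with no special structure, the existing theory covers regimes in which the solution resembles Brownian motion. Following Flandoli, Issoglio and Russo \cite{FIR}, Zhang and Zhao \cite{ZZ} proved well-posedness, Gaussian heat kernel bounds and, in the presence of a dissipative term, ergodicity for drifts in $H^{-\alpha,p}$ with $\alpha\le\frac12$ and $p>\frac d{1-\alpha}$. Rough path and paracontrolled methods reach $\alpha<\frac23$ \cite{DD,CC}. The scaling-critical order $-1$ has been approached or passed for divergence-free drifts \cite{GP,CHZ}. On large scales, Bricmont and Kupiainen \cite{BK} and Sznitman and Zeitouni \cite{SZ} proved that a small isotropic drift with finite range of dependence leaves the motion diffusive when $d\ge3$.

The correlations \eqref{cov} decay like $|x|^{2\gamma-2}$, which is too slow for this conclusion. Formal renormalization group calculations from the 1980s predict anomalous exponents that depend on $\wp$; see \cite{BCGL,HK} and the survey \cite{BG}. Rigorous results concern the two ends of the family. For $\wp=0$ and $\gamma=0$, the $\sqrt{\log t}$ diffusivity was established with increasing precision in \cite{CHT,CMOW,ABK1}. The case of $\wp=0$ and small $\gamma>0$ is treated by Armstrong, Bou-Rabee and Kuusi in \cite{ABK2}. The same authors \cite{ABK3} construct a scaling limit for $\wp=1$, $\gamma=0$ and weak disorder. At both ends the invariant measure is explicit and the generator has divergence form. Neither is true for $0<\wp<1$, and we know of no earlier proof of anomalous behavior in that range.

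We treat every $\wp\in(0,1)$. Set
\begin{equation}\label{theta}
\theta:=\frac{1-2\wp}{1-\wp}\in(-\infty,1).
\end{equation}
Our first result, Theorem \ref{T1}, says that for small $\gamma>0$ and any $\lambda>0$,
$$
\sup_{s\le t}|X^n_s|=t^{\frac12+\frac{\theta\gamma}4+o(\gamma)}\quad\text{almost surely for large }t.
$$
It also describes the mean square displacement on all time scales, uniformly in large $n$. The second, Theorem \ref{T2}, concerns $\gamma=0$ and small $\lambda$. It gives a quenched invariance principle with normalization $t^{1/2}(\log t)^{\theta/4}$. Consequently, as $n\to\infty$, the critical equation \eqref{SDE} explodes if $\wp<\frac12$, freezes if $\wp>\frac12$, and converges to a Brownian motion if $\wp=\frac12$.

The proofs are based on the resolvent $R_t=(I-t(\Delta+\lambda b_1\cdot\nabla))^{-1}$, which solves the closed equation
$$t\partial_tR_t=R_t^2-R_t .$$
We compare $R_t$ with the Brownian resolvent that has the same mean square displacement. To first order, the difference is a number $g(t)$ times an explicit operator that is linear in $b$. The quadratic term then gives a differential equation for $g$, which keeps $g$ small for all time. The obstacle is that squaring a random operator loses moments. We recover them by showing that the rare regions where the comparison fails have little effect on the next scale. This requires a bound on the time that the process spends in such regions.

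The comparison in H\"older norms, the removal of defects and a separate control of traps are ideas from \cite{BK,SZ}. Comparison with a Laplacian whose coefficient changes with the scale is central in \cite{ABK1,ABK2}. In place of independence we use the Gaussian H\"older inequality of \cite{CDP}.

Section 2 contains Gaussian estimates and the linearized renormalization step. In Section 3 we formulate the induction hypothesis and estimate the traps. In Section 4 we close the induction and compute the flow. The main theorems are stated and proved in Section 5.

From now on $d\ge3$, $\wp\in(0,1)$ and $\varrho$ are fixed, and $\gamma\le\frac1{100}$. The constants $c,C$, and those in $\lesssim$ and $O(\cdot)$, may depend on $d,\wp,\varrho$ and on moment exponents, but not on $\gamma,\lambda,n,t$. The symbols $\P,\E$ refer to $b$, and $\|\cdot\|_q$ is the norm of $L^q(\P)$. The symbols $\bP_x,\bE_x$ refer to the diffusion in a fixed environment. We write $\tau_U$ for the exit time from $U$, and $\zeta_t$ for an independent exponential time of mean $t$. The cube $MQ$ is concentric with $Q$ and $M$ times as large. Finally, $\id(x):=x$ and $\sq(x):=|x|^2$.

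\section{Preliminary}

\subsection{The Gaussian field}
The field $r^{1-\gamma}b(r\,\cdot)$ has the law of $b$. Whenever $r$ is taken as the unit of length, this field takes the place of $b$. For an open set $U$, let $\cH(U)$ be the closure in $L^2(\P)$ of $\{\<b,\phi\>:\phi\in C_c^\infty(U)\}$. A random variable \emph{depends on $U$} if it is measurable with respect to $\cH(U)$. Let $\cor(U,U')$ be the supremum of the correlations between elements of $\cH(U)$ and $\cH(U')$.

Since $0<\wp<1$, the norm $\|\<b,\phi\>\|_2$ is equivalent to the norm of $\phi$ in $\dot H^{1-\gamma-d/2}$. If $\phi$ is supported in $\overline{B(x,r)}$, duality and a cutoff therefore give
\begin{equation}\label{dual}
|\<\phi,f\>|\lesssim r^{1-\gamma}\|\<b,\phi\>\|_2\max_{j\le d}\,r^j\sup_{B(x,2r)}|\nabla^jf|.
\end{equation}
The same argument applies to an annulus. The covariance \eqref{cov} is smooth away from $0$ and homogeneous of degree $2\gamma-2$. Using \eqref{dual} in each variable, we get
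\begin{equation}\label{cor}
\begin{gathered}
\cor(B(x,r),B(y,r))\lesssim(1+|x-y|/r)^{2\gamma-2},\\
\cor\big(B(0,r),\{R<|x|<MR\}\big)\le C_M(r/R)^{1-\gamma}.
\end{gathered}
\end{equation}

\begin{lemma}\label{dec}
Let $Y_i\ge0$ depend on $U_i$ for $1\le i\le k$, and let $\mathsf p\ge\max_i\sum_j\cor(U_i,U_j)$. Then $\E\prod_iY_i\le\prod_i\|Y_i\|_{\mathsf p}$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1]{CDP}, this inequality holds for functions of jointly Gaussian finite-dimensional vectors whose covariance matrix is at most $\mathsf p$ times its block diagonal part. Schur's test verifies this condition for vectors taken from the spaces $\cH(U_i)$. Martingale convergence gives the general case.
\end{proof}

Let $Y\in L^2(\P)$ depend on $B(0,r)$. Its first Wiener chaos is $\<b,\phi\>$, with $\phi$ supported in the closed ball. We put $\Lambda(Y):=\<\phi,1\>$. By \eqref{dual},
\begin{equation}\label{Lam}
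|\Lambda(Y)|\lesssim r^{1-\gamma}\|Y\|_2 .
\end{equation}
By dyadic telescoping, $\Lambda$ extends to all $Y$ that can be approximated in $L^2$, with error $O(r^{-2})$, by variables depending on $B(0,r)$. It is the linear response to a constant drift: if $Y$ is a polynomial in $b$ and $e\in\R^d$, then Wick's formula gives
\begin{equation}\label{resp}
\Lambda(Y)e=\partial_s\E Y(b+se)|_{s=0}.
\end{equation}
A function of $b$ is called \emph{stationary} if it commutes with translations, and \emph{isotropic} if it commutes with all isometries. For a stationary field $w$ we write $\Lambda(w):=\Lambda(w(0))$. By translation invariance,
\begin{equation}\label{conv}
\Lambda(\nu*w)=\nu(\R^d)\Lambda(w)
\end{equation}
for every finite signed measure $\nu$ with exponential tails. If $w$ is an isotropic vector field, then $\E w=0$ and $\Lambda(w)$ is a multiple of the identity matrix. We regard it as a number.

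Let $(\Delta_j)_{j\ge0}$ be the inhomogeneous Littlewood--Paley blocks. For a stationary distribution $\xi$, put $N_{\alpha,q}(\xi):=\sum_j2^{-j\alpha}\|\Delta_j\xi(0)\|_q$. The next lemma says that on large scales a centered local field looks like a multiple of $b$.

\begin{lemma}\label{chaos}
Let $w$ be a centered stationary field such that $w(0)$ depends on $B(0,h)$. For $q\in[2,\infty)$,
$$
N_{5/4,q}(w-\Lambda(w)b)\lesssim h^{5/4}\|w(0)\|_q,\qquad N_{1/4,q}(w)\lesssim h^{1/4}\|w(0)\|_q .
$$
\end{lemma}
\begin{proof}
Assume $\|w(0)\|_q=1$. For all $j$ we have $\|\Delta_jw(0)\|_q\lesssim1$, and $\|\Lambda(w)\Delta_jb(0)\|_q\lesssim(2^jh)^{1-\gamma}$ by \eqref{Lam}. So it is enough to prove
\begin{equation}\label{LP}
\|\Delta_j(w-\Lambda(w)b)(0)\|_q\lesssim(2^jh)^{3/2}\quad\text{for }2^jh\le1 .
\end{equation}
The first chaos of $w(x)$ is $\<b(x+\cdot),\phi\>$. By \eqref{dual}, $|\hat\phi(k)-\hat\phi(0)|\lesssim h^{2-\gamma}|k|$ for $h|k|\lesssim1$. Hence the first chaos contributes $O((2^jh)^{2-\gamma})$ to \eqref{LP}. Let $w'$ be the sum of the higher chaoses.

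The spectral density in \eqref{cov} is a constant multiple of $\int_0^\infty s^{d+2\gamma-3}|sk|^2\hat\varrho(sk)^2\Sigma(k)\dif s$, and $|k|^2\Sigma(k)$ is a polynomial. Thus we may realize $b$ as an integral of independent layers, the layer $s$ having range of dependence $2s$. Let $\mathcal G_i$ be generated by the layers $s>2^ih$. Their sum is a smooth field whose derivatives of order $l$ have size $(2^ih)^{\gamma-1-l}$. By \eqref{dual}, the map $\E[\,\cdot\,|\mathcal G_i]$ has norm at most $\epsilon_i:=C2^{-i(1-\gamma)}$ on $\cH(B(0,h))$. On the $l$-th chaos over this space it has norm at most $(\sqrt q\,\epsilon_i)^l$ from $L^2$ to $L^q$, by hypercontractivity \cite[Chapters 4 and 5]{J}. Summing over $l\ge2$ when $\epsilon_i$ is small, and using Jensen's inequality otherwise, we see that $w_i:=\E[w'|\mathcal G_i]$ satisfies $\|w_i(0)\|_q\lesssim\epsilon_i^2$.

Put $w_{-1}:=w'$. Given $\mathcal G_i$, the field $w_{i-1}-w_i$ is centered and has range of dependence $O(2^ih)$. Cut space into cubes of this size, and split them into $2^d$ conditionally independent families. The Marcinkiewicz--Zygmund and Minkowski inequalities give
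$$
\|\Delta_j(w_{i-1}-w_i)(0)\|_q\lesssim\epsilon_i^2\min\{1,(2^{i+j}h)^{d/2}\}\lesssim\epsilon_i^2(2^{i+j}h)^{3/2},
$$
because $d\ge3$. Summing over $i\ge0$ proves \eqref{LP}.
\end{proof}

\subsection{Random kernels}\label{ker}
Our small parameter is $\eps:=\lambda+\sqrt\gamma$. Given a number $g\in(0,\sqrt\eps\,]$, put
$$\eta:=g^{100},\qquad \ell:=\exp\sqrt{\log(1/g)}.$$
We write $A\preceq A'$, or $A=\tO(A')$, if for every $\nu>0$ we have $|A|\le g^{-\nu}A'$ once $\eps$ is small enough. For example, $\ell\preceq1$ and $g^{-C\gamma}\preceq1$. A random variable is \emph{negligible} if each of its $L^q$ norms is $\tO(g^k)$ for every $k$. Only finitely many values of $\nu,q,k$ are used in the end.

For a continuous function $f$, define
$$
[f]_{r,x}:=\sup_{B(x,2r)}|f|+\sup_{y,y'\in B(x,2r)}\frac{|f(y)-f(y')|}{(|y-y'|/r)^{1/2}+\eta},\qquad[f]_r:=\sup_x[f]_{r,x}.
$$
For $h\le1$ we have
\begin{equation}\label{scale}
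[f]_h\le[f]_1\le3\eta^{-1}\sup|f|,\qquad[f]_{1,0}\lesssim h^{-1/2}\sup_{|x|\le2}[f]_{h,x}.
\end{equation}
A \emph{kernel} is a stationary random operator $Ff(x)=\int f(y)F(x,\dif y)$ that maps bounded continuous functions to continuous ones. Set
$$
|F|_{r,x}:=\sup_{[f]_r\le1}[Ff]_{r,x},\qquad|F|^*_{r,x}:=\sup_{|f|\le1}[Ff]_{r,x},\qquad\|F\|_{r,q}:=\big\||F|_{r,0}\big\|_q .
$$
Replacing $g$ by $g^{1+o(1)}$ changes these quantities by a factor $\tO(1)$.

\begin{definition}
A kernel $F$ has \emph{range} $R$ if $F(0,\cdot)$ is supported in $B(0,R)$ and depends on that ball. It is \emph{local at scale $h$} if it has range $C\ell h$ and the total variation of $F(0,\cdot)$ is at most $C$. Let $\tv(F)$ be the supremum over $|x|\le1$ of the total variation of $F(x,\cdot)$. We call $F$ \emph{quasi-local} if there are kernels $F^R$ of range $R$, for $R\ge1$, such that for all $q$,
$$\|\tv(F)\|_q\le C_qg^{-C},\qquad\|\tv(F-F^R)\|_q\le C_qg^{-C}e^{-R^c}.$$
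\end{definition}

Sums and products of quasi-local kernels are quasi-local; for a product take $F^{R/2}G^{R/2}$. By \eqref{scale}, $|F-F^\ell|^*_{1,0}$ is negligible. Replacing $F$ by $F^\ell$, and using a union bound and \eqref{Lam}, we obtain for quasi-local $F,G$ and $q\ge2$, up to negligible errors,
\begin{equation}\label{alg}
\begin{gathered}
\|FG\|_{1,q}\preceq\|F\|_{1,2q}\|G\|_{1,2q},\\
\|F\id(0)\|_q+\|F\sq(0)\|_q+|\Lambda(F\id(0))|\preceq\|F\|_{1,q}.
\end{gathered}
\end{equation}

Let $\pi_h:=(I-h^2\Delta)^{-1}$ and $\pi:=\pi_1$. For $h\le1$ and $u=h^2$, define
$$
S_h:=u+(1-u)\pi,\qquad\cT_hF:=u^{-1}S_hFS_h .
$$
Then $S_h\pi_h=\pi$ and $u^{-1}S_h=(I-(1-u)\pi_h)^{-1}$. The map $\cT_h$ is the linearized passage from the resolvent at length $h$ to the resolvent at length $1$. By \eqref{scale} and a union bound,
\begin{equation}\label{crude}
\|\cT_hF\|_{1,q}\lesssim h^{-4}\|F\|_{h,q},\qquad q\ge d.
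\end{equation}
For local kernels much more is true. Let $\beta:=b_N$ with $N\in[g^{-20},g^{-40}]$, and put
$$\cB:=\beta\cdot\nabla,\qquad\cP:=\pi\cB\pi .$$
The kernel $\cP$ is quasi-local.

\begin{lemma}\label{lin}
Let $q\ge10d$, $h\in[g^{10},1]$ and $u=h^2$. Let $F$ be isotropic and local at scale $h$, with $F1=0$ and $e:=\|F\|_{h,q}\le1$. Put
$$\mathsf a(F):=u^{-1}|\E F\sq(0)|,\qquad\mathsf c(F):=u^{-1}\Lambda(F\id).$$
Then $\|\cP\|_{1,q}\lesssim1$, $\mathsf a(F)+|\mathsf c(F)|\preceq e$, and
$$
\|\cT_hF-\mathsf c(F)\cP\|_{1,q}\preceq h^{1/4}e+\mathsf a(F)+g^5 .
$$
\end{lemma}
\begin{proof}
We first note that for stationary $\xi$, $0<\alpha\le\frac54$ and $\alpha'>\alpha$,
\begin{equation}\label{young}
\Big\|\sup_{\|\psi\|_{C^{\alpha'}}\le1}[\pi(\xi\psi)]_{1,0}\Big\|_q\lesssim N_{\alpha,q}(\xi).
\end{equation}
Indeed, by Fubini's theorem $N_{\alpha,q}(\xi)$ controls in $L^q(\P)$ the $H^{-\alpha,q}$ norm of $\xi$ on any unit ball. Functions in $C^{\alpha'}$ are multipliers of $H^{-\alpha,q}$ \cite[Section 2.8]{Tr}, and $\pi$ maps this space into $H^{3/4,q}\subset C^{1/2}$. Distant balls contribute exponentially little.

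Let $[f]_1\le1$. Mollifying at scale $\eta^2$, write $f=f_1+f_2$ with $\|f_1\|_{C^{1/2}}\lesssim1$ and $|f_2|\lesssim\eta$. The contribution of $f_2$ to $\cP f$, $\pi Ff$ and $u^{-1}\pi F\pi f$ is $\tO(g^{60})$. The function $U:=\pi f_1$ is bounded in $C^{5/2}$. Since $N_{5/4,q}(\beta)\lesssim1$, \eqref{young} gives the bound for $\cP$.

Put $\Phi:=\sup_x|F|_{h,x}/(1+|x|)$, so that $\|\Phi\|_q\lesssim h^{-d/q}e\le h^{-1/10}e$. Since $F$ is local and $F1=0$, we may subtract a constant from a test function and then cut it off. This gives
\begin{equation}\label{gain}
[F\psi]_{h,x}\preceq h^\alpha|F|_{h,x}\|\psi\|_{C^\alpha},\qquad\alpha\in\{\tfrac12,1\}.
\end{equation}
Now expand
$$\cT_hF=uF+(1-u)(F\pi+\pi F)+(1-u)^2u^{-1}\pi F\pi .$$
By \eqref{scale} and \eqref{gain}, the functions $uFf$, $F\pi f$ and $\pi Ff_1$ are all $\tO(h^{1/2}\Phi)$ in $[\,\cdot\,]_{1,0}$. For the last term, Taylor's formula gives
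$$
u^{-1}FU(x)=w(x)\cdot\nabla U(x)+\tfrac12M(x):\nabla^2U(x)+\tO(h^{1/2}|F|_{h,x}),
$$
where $w:=u^{-1}F\id$ and $M(x):=u^{-1}\int(y-x)^{\otimes2}F(x,\dif y)$. Here $\|w(0)\|_q\preceq e/h$ and $\|M(0)\|_q\preceq e$. This bounds $\mathsf a(F)$ and, by \eqref{Lam}, also $\mathsf c(F)=\Lambda(w)$. Isotropy gives $\E w=0$ and $|\E M|\lesssim\mathsf a(F)$. By Lemma \ref{chaos},
$$
N_{5/4,q}(w-\mathsf c(F)b)+N_{1/4,q}(M-\E M)\preceq h^{1/4}e .
$$
Finally, $N_{5/4,q}(b-\beta)\lesssim N^{-1/4}\le g^5$. We conclude by \eqref{young}, with $\nabla U\in C^{3/2}$ and $\nabla^2U\in C^{1/2}$.
\end{proof}

\section{Resolvents and traps}

In this section and the next, $X$ solves \eqref{SDE} with $n=1$. Let $R_tf(x):=\bE_xf(X_{\zeta_t})$. The resolvent identity reads
\begin{equation}\label{res}
R_t=R_{ut}\big(u+(1-u)R_t\big),\qquad t\partial_tR_t=R_t^2-R_t .
\end{equation}
Define the length, the diffusivity, the mobility and the coupling at time $t$ by
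$$
r(t)^2:=\frac{\E\bE_0|X_{\zeta_t}|^2}{2d},\quad D(t):=\frac{r(t)^2}t,\quad\mu(t):=\frac{\Lambda(R_t\id-\id)}t,\quad g(t):=\frac{\mu(t)r(t)^\gamma}{D(t)} .
$$
We have $\sup_{B(0,R)}|b_1|\le\sqrt R$ outside an event of probability $Ce^{-cR}$. So $X$ does not explode, and for fixed $t$ its annealed chance of leaving $B(0,R)$ before $\zeta_t$ decays faster than any power of $R$. Together with \eqref{res}, this shows that the four functions are well defined and $C^1$. A prime will denote $t\partial_t$. Put
$$E_t:=R_t-\pi_{r(t)}.$$
\emph{In the units of $t$} means that time is divided by $t$ and length by $r(t)$, and that $g=g(t)$ is used in Subsection \ref{ker}. In these units $E_t$ becomes $E=R_1-\pi$, and $\Lambda(E\id)=g$.

\begin{definition}
Fix $p:=40d$, $\kappa:=\frac1{200}$ and $\iota:=\frac\kappa{10d}$, and write $\delta:=g^{1-\kappa}$. We say that $(\bH_T)$ holds if for all $t\in[1,T]$ we have $r(t)\ge\frac12$, $0<g(t)\le\sqrt\eps$ and, in the units of $t$,
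$$\big\||E|_{1,0}+(|E|^*_{1,0}-\ell)^+\big\|_p\le\delta .$$
We say that the improved bound $(\bI_t)$ holds if, in the units of $t$, there is a random variable $Z$ with
$$|E|_{1,0}\le Z,\qquad|E|^*_{1,0}\le C+Z,\qquad\|Z\|_p\le g^{\iota/6}\delta .$$
\end{definition}

Throughout, $\eps$ is assumed small, independently of $T$.

\subsection{Brownian scales}
\begin{lemma}\label{weak}
Let $X^k$ be nonexplosive diffusions whose resolvents satisfy $R^k_1f\to\pi f$ locally uniformly for every $f\in C_c^\infty$. If $X_0^k=x_k\to x$, then $X^k$ converges in law to $x+\sqrt2B$.
\end{lemma}
\begin{proof}
This is the perturbed test function method \cite[Section 4.8]{EK}. For $\varphi\in C_c^\infty$, put $f=\varphi-\Delta\varphi$ and $U_k=R_1^kf$. Then $U_k(X^k_s)-\int_0^s(U_k-f)(X^k)$ is a martingale, and $U_k\to\varphi$ locally uniformly. So, until the exit from a fixed ball, $\varphi(X^k_s)-\int_0^s\Delta\varphi(X^k)$ differs from a martingale by $o(1)(1+s)$. Taking bump functions for $\varphi$, we get
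$$\limsup_k\sup_{|y|\le M}\bP^k_y(\tau_{B(y,a)}\le s)\le C_as .$$
By the strong Markov property and Aldous' criterion, the stopped processes are tight. Every limit solves the martingale problem for $\Delta$ until it leaves the ball, and the ball is arbitrary.
\end{proof}

Call a pair $(r,t)$ with $r\ge\frac12$ a \emph{Brownian scale} if $\|R_t-\pi_r\|_{r,1}\le\eps^{1/4}$ for some choice of $g$. Under $(\bH_T)$, the pair $(r(t),t)$ is a Brownian scale for every $t\in[1,T]$. Lemma \ref{weak} and a subsequence argument give the following fact.
\begin{equation}\label{BM}
\parbox{0.85\textwidth}{As $\eps\to0$, the quenched law of $r^{-1}X_{t\,\cdot}$ started at $x$ tends to that of $x+\sqrt2B$, locally uniformly in $x$, in $\P$-probability, and uniformly over Brownian scales.}
\end{equation}
Note also that the law of $X$ killed outside a set depends on the unit neighborhood of that set.

\begin{lemma}\label{loc}
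If $(r,t)$ is a Brownian scale, then for $R\ge1$,
$$\E\sup_{|x|\le Rr}\bP_x(\tau_{B(x,Rr)}\le\zeta_t)\le Ce^{-R^c}.$$
\end{lemma}
\begin{proof}
Let $A$ be a large integer. Call a cube $Q$ of side $A^kr$ \emph{fast} if
$$\sup_{x\in Q}\bE_xe^{-\tau_{3Q}/t}>(1-c_0)^{2^k},$$
and let $a_k$ be the probability of this event. For a suitable $c_0=c_0(d)>0$, \eqref{BM} gives $a_0\to0$ as $\eps\to0$.

Divide $3Q$ into cubes of side $A^{k-1}r$. Suppose that any two fast subcubes are within distance $A^{k-1/2}r$. Then two of the surfaces $\partial(\frac32Q)$, $\partial(2Q)$, $\partial(\frac52Q)$ meet no fast subcube. The strong Markov property at these two surfaces shows that $Q$ is not fast. For large $A$, Lemma \ref{dec} applies to two subcubes at a greater distance with $\mathsf p=\frac43$. Hence $a_k\le(3A)^{2d}a_{k-1}^{3/2}$, and so $a_k\le\exp(-(3/2)^k)$. To finish, take the largest $k$ with $3\sqrt dA^k\le R$, and cover $B(0,Rr)$ by boundedly many cubes of side $A^kr$.
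\end{proof}

Stopping both processes at distance $Rr/2$ from their starting point, we see that $R_t-\pi_r$ is quasi-local when $r$ is the unit of length. The choice $R=\ell$ gives its \emph{local version}. This kernel is isotropic, annihilates constants, and has total variation at most $2$. It differs negligibly from $R_t-\pi_r$.

\begin{lemma}\label{init}
Let $T_0:=\lambda^{-3\iota}$. Then $(\bH_{T_0})$ holds. For $t\in[1,T_0]$ we have $(\bI_t)$, and both $D(t)$ and $\mu(t)/\lambda$ equal $1+O(\lambda^{1/2})$.
\end{lemma}
\begin{proof}
Divide time by $t$ and length by $\sqrt t$, and use $g=\lambda$ in Subsection \ref{ker}. The drift becomes $\bar b=\lambda\sqrt t\,b_1(\sqrt t\,\cdot)$, and $\|\sup_{B(0,1)}|\bar b|\|_q\lesssim\lambda t$. For $|f|\le1$, the function $U=R_1f$ solves $U-\Delta U=f+\bar b\cdot\nabla U$. The interior gradient estimate gives $|\nabla U(x)|\lesssim1+\sup_{B(x,1)}|\bar b|$. Since $U-\pi f=\pi(\bar b\cdot\nabla U)$, it follows that
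$$\big\||R_1-\pi|^*_{1,0}\big\|_q\lesssim\lambda t .$$
So the scale is Brownian, and \eqref{alg} gives $|D(t)-1|\preceq\lambda t$. Next, $R_1\id-\id=\pi\bar b+(R_1-\pi)\bar b$. The functional $\Lambda$ equals $\lambda t^{\gamma/2}$ on the first term. It is $\tO(\lambda^2t^2)$ on the second, by Lemma \ref{loc} and \eqref{Lam}. This proves the assertions on $D$ and $\mu$, and shows that $g(t)=\lambda^{1+o(1)}$. The remaining assertions follow from $|\pi_r-\pi|^*_{1,0}\lesssim|r-1|$ and $3\iota\le\kappa/10$.
\end{proof}

\begin{lemma}\label{slow}
Assume $(\bH_T)$. For $t\in[1,T]$, in the units of $t$,
\begin{equation}\label{exact}
(\log D)'=\frac1{2d}\E E^2\sq(0)=\tO(\delta^2),\qquad(\log\mu)'=\frac1g\Lambda(E^2\id)=\tO(\delta^2/g).
\end{equation}
In particular $r$ is increasing, and $|(\log g)'|\le\gamma+g^{1/2}$.
\end{lemma}
\begin{proof}
By \eqref{res}, $R'=\pi^2-\pi+\pi E+E\pi-E+E^2$. The convolution $\E E$ annihilates polynomials of degree at most two, by isotropy and the definition of $r$. Also $(\pi^2-\pi)\sq=2d$. This gives the first identity. The field $m=R\,\id-\id=E\id$ satisfies $m'=\pi m+E^2\id$, so \eqref{conv} gives the second. The bounds follow from \eqref{alg}.
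\end{proof}

We record a consequence. Work in the units of $t\le T$. Let $u=h^2\in[g^{16},1]$ with $ut\ge1$, and put $\bar E_u:=R_u-\pi_h$. By Lemma \ref{slow}, the coupling at time $u$ is $g^{1+o(1)}$ and the length is $h(1+\tO(\delta^2))$. Therefore
\begin{equation}\label{window}
\|\bar E_u\|_{h,p}\preceq\delta,\qquad\mathsf a(\bar E_u)\preceq\delta^2,\qquad\mathsf c(\bar E_u)=g+\tO(\delta^2).
\end{equation}

\subsection{Estimates of traps}
Define the \emph{cost} of a closed cube $Q$ by
$$\cC(Q):=-\log\min_{Q'}\inf_{x\in Q}\bP_x(X\text{ hits }Q'\text{ before leaving }5Q),$$
where $Q'$ runs over the $2d$ translates of $Q$ that share a face with it.

\begin{lemma}\label{cost}
Assume $(\bH_T)$. If the side of $Q$ lies in $[r(1),r(T)]$, then $\E e^{q\cC(Q)}\le C_q$ for all $q$.
\end{lemma}
\begin{proof}
Let $\Psi_r(y):=\P(\cC(Q)>y)$ for a cube $Q$ of side $r$. Fix a large integer $M$. We claim that if $r/M^{10}\ge r(1)$, then
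\begin{equation}\label{rec}
\Psi_r(6dy)\le C_M\max_{j\in\{4,7,10\}}\Psi_{r/M^{10}}(y/M^j)^{M^{j+1/2}} .
\end{equation}
Divide $10Q$ into subcubes of side $r/M^{10}$, indexed by points of $\mathbb Z^d$. Call a subcube \emph{$j$-expensive} if its cost exceeds $y/M^j$. Let $\Omega_j$ be the event that there are $M^{j+1}$ such subcubes whose projections on some coordinate $2$-plane are distinct. For $k$ subcubes with distinct projections, \eqref{cor} allows $\mathsf p=Ck^{1/50}$ in Lemma \ref{dec}. For $k\le M^{11}$ this is at most $M^{1/2}$. So $\P(\Omega_j)$ is bounded by the right side of \eqref{rec}.

Suppose that none of $\Omega_4,\Omega_7,\Omega_{10}$ occurs. We show that from any point of $3Q$, with probability at least $e^{-6y}$, the process follows a prescribed segment of length at most $2r$ in a coordinate direction, up to an error $r/(20d)$ in each coordinate. Then $d$ such moves lead from $Q$ into $Q'$ without leaving $5Q$, which proves \eqref{rec}. Let the direction be $e_1$.

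First let the process run until it reaches a subcube with no $4$-expensive subcube within $\ell^\infty$ index distance $M^4$. This happens before any coordinate has changed by $r/(30d)$. Otherwise we would find $M^5$ subcubes that are $4$-expensive and differ in that coordinate, and $\Omega_4$ would occur. Take the subcube reached as the origin. At each height $l$ with $|l|\le M^4$, consider
\begin{align*}
&\text{the columns }\{ie_1+ke_2+le_3:0\le k\le M^7\},&&1\le i\le M^4,\\
&\text{the rows }\{ie_1+ke_2+le_3:|i|\le2M^{10}\},&&1\le k\le M^7.
\end{align*}
Since $\Omega_7$ fails, there are fewer than $M^4$ heights at which every column contains a $7$-expensive subcube. Since $\Omega_{10}$ fails, there are fewer than $M^4$ heights at which every row contains a $10$-expensive subcube. So some height has a free column and a free row, and these intersect. Go to the column in at most $2M^4$ steps, along it to the row in at most $M^7$ steps, and along the row in at most $3M^{10}$ steps. The total cost is at most $6y$, as required.

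Put $\alpha=\frac{41}{40}$, and choose $M$ so that also $M^{1/4}\ge2(6d)^\alpha$. Take $K\ge1$ with $e^K\ge C_M$, and let $y_0$ be a large constant. We prove by induction on the scale that
\begin{equation}\label{tail}
\Psi_r(y)\le\exp(-K(y/y_0)^\alpha),\qquad y\ge y_0 .
\end{equation}
For $r\le2M^{10}$, put $v:=r\lambda\sup_{5Q}|b_1|$. Brownian motion reaches $Q'$ inside $5Q$ within time $r^2/(1+v)$ with probability at least $e^{-C(1+v)}$. Girsanov's theorem and the Cauchy--Schwarz inequality give $\cC(Q)\le C(1+v)$, and \eqref{tail} follows for small $\lambda$.

For larger $r$ and $y\le6dM^{10}y_0$, the bound holds because $\Psi_r(y_0)\to0$ uniformly in $r$, by \eqref{BM}. For the remaining $y$, \eqref{rec} and the induction hypothesis give $\Psi_r(y)\le C_M\exp(-2K(y/y_0)^\alpha)$, since $j(\alpha-1)\le\frac14$. This proves \eqref{tail}. The lemma follows because $\alpha>1$.
\end{proof}

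\begin{lemma}\label{occ}
Let $q<\infty$ and $\nu>0$, and assume $(\bH_T)$ with $\eps\le\eps(q,\nu)$. For $1\le s\le t\le T$ and a cube $Q$ of side $r(s)$,
\begin{equation}\label{occ1}
\big\|\sup_x\,tR_t(x,Q)\big\|_q\le C_{q,\nu}\,s\,(t/s)^\nu .
\end{equation}
If $(\bH_T)$ holds for all $T$, then also $\E\bE_0\tau_{B(0,r(t))}\lesssim t$ for $t\ge1$.
\end{lemma}
\begin{proof}
Let $A$ be a large integer. Use nested grids whose cubes of generation $k$ have side $A^kr(1)=r(t_k)$, where $t_k\le T$. By Lemma \ref{slow}, $t_{k+1}/t_k\in[A^2/2,2A^2]$. For $Q$ of generation $k$, put
\begin{align*}
\Gamma(Q)&:=t_k^{-1}\sup_x\bE_x\int_0^{\tau_{20Q}}1_Q(X_v)\dif v,\\
W(Q)^{-1}&:=\inf_{x\in\partial(20Q)}\bP_x(X\text{ leaves }40AQ\text{ before hitting }5Q).
\end{align*}
Let $Q'$ be a child of $Q$ and let $U\subset Q'$. Counting the excursions from $Q'$ to $\partial(20Q')$ gives
\begin{equation}\label{exc}
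\sup_x\bE_x\int_0^{\tau_{20Q}}1_U(X_v)\dif v\le W(Q')\sup_x\bE_x\int_0^{\tau_{20Q'}}1_U(X_v)\dif v .
\end{equation}

(i) \emph{Products along a chain.} By following a straight row of cubes and using Lemma \ref{cost}, we see that all moments of $W(Q)$ are bounded in terms of $A$. By \eqref{BM} and the transience of Brownian motion, $W(Q)\le C(d)$ with probability tending to one as $\eps\to0$. Likewise there is $C_0=C_0(d)$ such that $Q$ is \emph{slow}, meaning $\Gamma(Q)>C_0$, with probability tending to zero.

Let $n(Q)$ be the number of slow siblings of $Q$ not contained in $100Q$, and put $Z(Q):=W(Q)(100^d+n(Q))$. There is then $C_1=C_1(d)$ such that $\|Z(Q)\|_{q'}\le C_1$ whenever $\eps\le\eps(A,q')$. Consider a chain $Q_m\subset Q_{m+1}\subset\dots\subset Q_n$ and a point $y\in Q_m$. For $k\ge1$, the variable $Z(Q_k)$ depends on $\{cA^k<|x-y|<CA^{k+1}\}$, and $Z(Q_0)$ depends on $B(y,CA)$. By \eqref{cor}, Lemma \ref{dec} applies with an exponent that depends only on $A$. Hence, for small $\eps$,
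\begin{equation}\label{chain}
\Big\|\prod_{m\le k<n}Z(Q_k)\Big\|_{6q}\le C_1^{n-m}.
\end{equation}

(ii) \emph{Moments of $\Gamma$.} Sum \eqref{exc} over the children of $Q$, separating the slow ones from the others. This gives
$$
\Gamma(Q)\le2A^{-2}\sum_{Q'}W(Q')\Gamma(Q')\le4\max_{Q'}Z(Q')\max\{C_0A^d,\,A^{-2}\Gamma(Q')\}.
$$
Iterating, we get
$$
\Gamma(Q_n)\le C_A\max_{m\le n}\max_{Q_m\subset Q_n}\big(1+1_{\{m=0\}}\Gamma(Q_m)\big)\prod_{m\le k<n}4A^{-2}Z(Q_k).
$$
The Girsanov argument in Lemma \ref{cost} gives $\Gamma(Q_0)\le\exp(C+C\sup_{20Q_0}|b_1|)$. We may assume $q\ge d$ and $A\ge8C_1$. Then \eqref{chain} yields
$$
\E\Gamma(Q_n)^{3q}\le C_{A,q}\sum_{j\ge0}A^{dj}(4C_1A^{-2})^{3qj}\le C_{A,q}.
$$
Since $\bE_x\tau_{Q_n}\le t_n\Gamma(Q_n)$, the last assertion of the lemma follows by stationarity.

(iii) \emph{The exponential clock.} Let $n$ be maximal with $t_n\le t$, and put
$$V^{-1}:=\inf_{x\in Q_n}\bE_x\big(1-e^{-\tau_{3Q_n}/t}\big).$$
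For $k\le n$, concavity gives $1-e^{-\tau/t}\ge(t_k/t)(1-e^{-\tau/t_k})$. So Lemma \ref{loc} at time $t_k$ shows that $\P(V>2t/t_k)\le C\exp(-A^{c(n-k)})$. In any case $V\le Ct(1+\sup_{3Q_n}|b_1|)$, because $\tau_{3Q_n}\ge c/(1+\sup_{3Q_n}|b_1|)$ with probability at least $\frac12$. Thus all moments of $V$ are bounded in terms of $A$.

Counting the excursions from $Q_n$ that start before $\zeta_t$, and iterating \eqref{exc}, we find
$$\sup_x\,tR_t(x,Q_m)\le V\,t_m\Gamma(Q_m)\prod_{m\le k<n}W(Q_k).$$
The $L^q$ norm of the right side is at most $C_{A,q}t_mC_1^{n-m}$. Choose $A$ with $C_1\le A^\nu$, and choose $m$ maximal with $t_m\le s$. Covering $Q$ by $C_A$ cubes of generation $m$ proves \eqref{occ1}.
\end{proof}

\section{Renormalization of the resolvent equation}

We first improve the bound on $E_t$ without losing any moments.

\begin{theorem}\label{stab}
If $(\bH_T)$ holds, then $(\bI_t)$ holds for all $t\in[1,T]$.
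\end{theorem}
\begin{proof}
By Lemma \ref{init} we may assume $t\ge T_0$. Work in the units of $t$, and put $h:=g^\iota$ and $u:=h^2$. Lemma \ref{slow} gives $ut\ge1$. Let $F$ be the local version of $\bar E_u$. By $(\bH_T)$ there is a number $K$ with $1\le K\preceq1$ such that
$$\phi(x):=|F|_{h,x}+(|F|^*_{h,x}-K)^+\quad\text{satisfies}\quad\|\phi(x)\|_p\preceq\delta .$$
Let $\Phi$ be the maximum of $\phi$ over $\frac hd\mathbb Z^d\cap B(0,3\ell)$. Then $\|\Phi\|_p\preceq h^{-1/40}\delta$. For $|x|\le2\ell$ we have $|F|_{h,x}\lesssim\Phi$ and $|F|^*_{h,x}\lesssim K+\Phi$.

(i) \emph{Removing the defects.} Call $z$ a \emph{defect} if $\phi(z)>g^{3/4}$. This has probability at most $g^{24}$. Let $\chi$ be the convolution of $\varrho_{1/h}$ with the indicator of the set of non-defects, and put $\tilde F:=\chi F$. This kernel is isotropic and local at scale $h$. In every environment,
\begin{equation}\label{rep}
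[\tilde F\psi]_h\lesssim g^{3/4}[\psi]_h,\qquad[\tilde F\psi]_h\lesssim K\sup|\psi| .
\end{equation}
Moreover $\|\tilde F\|_{h,p}\preceq\delta$, and H\"older's inequality gives $\|F-\tilde F\|_{h,2}\le g^6$. By \eqref{window} and Lemma \ref{lin},
\begin{equation}\label{linpart}
\|\cT_h\tilde F\|_{1,p}\preceq g+h^{1/4}\delta .
\end{equation}

(ii) \emph{The equation without defects.} Let $f$ be continuous with $|f|\le1$. By \eqref{rep}, a Neumann series in $[\,\cdot\,]_h$ solves
$$U=\pi f+u^{-1}S_h\tilde FV,\qquad V:=uf+(1-u)U .$$
The first equation is equivalent to $U=(\pi_h+\tilde F)V$. We can write
$$
U=\pi f^\sharp+U^\flat,\qquad f^\sharp:=f+(1-u)\tilde Ff,\qquad U^\flat:=u\tilde Ff+\tfrac{1-u}uS_h\tilde FU .
$$
Here $|f^\sharp|\le3$, and \eqref{rep} gives $[U^\flat]_h\lesssim uK+u^{-1}g^{3/4}(1+[U^\flat]_h)$. Hence
\begin{equation}\label{Ureg}
[U^\flat]_h\le h,\qquad[U]_1\le C .
\end{equation}
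If also $[f]_1\le1$, then the Neumann series and \eqref{scale} give
\begin{equation}\label{neu}
[U-\pi f-(\cT_h\tilde F)f]_1\lesssim h^{-5}g^{3/2}\le g .
\end{equation}

Put $\omega:=\min\{1,\Phi\}$ if $[f]_1\le1$, and $\omega:=1$ otherwise. Apply $F$ to the three terms of $V=uf+(1-u)(\pi f^\sharp+U^\flat)$, and note that $\pi f^\sharp$ is Lipschitz. The bound on the total variation gives $|FV|\preceq h$. Combining this with \eqref{gain} and \eqref{Ureg}, we get for $|x|\le2\ell$
\begin{equation}\label{source}
|FV(x)|\preceq h\omega,\qquad[FV]_{h,x}\preceq h\omega(1+\Phi).
\end{equation}

(iii) \emph{The time spent near defects.} Fix a large integer $k$. By \eqref{cor} and Lemma \ref{dec}, $k$ given points at mutual distances at least $C_k\ell h$ are all defects with probability at most $g^{12k}$. Integrating over $k$-tuples, grouped into clusters, shows that the volume $v$ of the set of defects in $B(0,2\ell)$ satisfies
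$$\E(v/h^d)^k\le C_k\ell^{dk}\sum_{j\le k}(h^{-d}g^{12})^j\preceq1 .$$
Now $1-\chi\le\sum_Qc_Q1_Q$ on $B(0,\ell)$, where $Q$ runs over the grid cubes of side $h$ that meet this ball, and $\sum_Qc_Q\lesssim v/h^d$. Apply Lemma \ref{occ} to these cubes with $\nu=\frac1{32}$. Since $k$ and $q$ are arbitrary, Chebyshev's inequality shows that
\begin{equation}\label{few}
\sup_x\,u^{-1}R_1\big((1-\chi)1_{B(0,\ell)}\big)(x)\le h^{-1/8}
\end{equation}
outside an event of negligible probability. On that event we use the trivial bound $|E|^*_{1,0}\le6/\eta$, which adds a negligible term to $Z$. From now on assume \eqref{few}.

(iv) \emph{Restoring the defects.} By \eqref{res}, the function $Y:=R_1f-U$ satisfies
\begin{equation}\label{Y}
Y=(1-u)R_uY+H,\qquad H:=(1-\chi)FV+(\bar E_u-F)V .
\end{equation}
Solving this equation gives $Y=H+\frac{1-u}uR_1H$. Both $H$ and $Y$ are bounded by a constant. The second term of $H$ has a negligible effect, uniformly in $f$. By Lemma \ref{loc}, so have the values of $H$ outside $B(0,\ell)$. We omit such errors below. From \eqref{source} and \eqref{few},
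$$\sup_{B(0,4)}|Y|\preceq h^{7/8}\omega .$$
Insert this bound in the right side of \eqref{Y}. For $|x|\le2$ we have $|R_u|^*_{h,x}\preceq1+\Phi$, and the values of $Y$ outside $B(0,3)$ have a negligible effect. So $[Y]_{h,x}\preceq h^{7/8}\omega(1+\Phi)$, and by \eqref{scale},
$$[Y]_{1,0}\preceq h^{3/8}\omega(1+\Phi).$$
If $[f]_1\le1$, then $\omega(1+\Phi)\le2\Phi$. Together with \eqref{Ureg} and \eqref{neu}, this proves $|E|_{1,0}\le Z$ and $|E|^*_{1,0}\le C+Z$, where up to a negligible term
$$Z=|\cT_h\tilde F|_{1,0}+Cg+h^{1/4}\Phi .$$
By \eqref{linpart} and $g\le h\delta$, we have $\|Z\|_p\preceq h^{1/5}\delta$. This implies $(\bI_t)$.
\end{proof}

Next we compute the leading terms in \eqref{exact}.

\begin{theorem}\label{flow}
Assume $(\bH_T)$, and let $t\le T$ satisfy $t\ge g(t)^{-16}$. Then
\begin{align}
(\log D)'&=\frac{g^2}{2d}\big(1-2\wp+O(\gamma+g^{1/100})\big),\label{Dflow}\\
(\log g)'&=\frac\gamma2-\frac{g^2}{2d}\big(1-\wp+O(\gamma+g^{1/100})\big),\label{gflow}\\
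\E|\bE_0X_{\zeta_t}|^2&=\tfrac12g^2r(t)^2\big(1+O(\gamma+g^{1/100})\big).\label{mean}
\end{align}
\end{theorem}
\begin{proof}
Work in the units of $t$. Take $\beta=b_N$ with $N=g^{-40}$, put $s:=g^{16}$ and $u_0:=g^{1/4}$, and write $h=\sqrt u$ throughout.

(i) \emph{First order.} We have $u\partial_uS_h=S_h(I-\pi_h)$, and by \eqref{res},
$$u\partial_u\bar E_u=\pi_h\bar E_u+\bar E_u\pi_h-\bar E_u+\bar E_u^2 .$$
Hence $u\partial_u(\cT_h\bar E_u)=\cT_h(\bar E_u^2)$, that is,
\begin{equation}\label{duh}
E=\cT_{\sqrt s}\,\bar E_s+\int_s^1\cT_h(\bar E_u^2)\frac{\dif u}u .
\end{equation}
By \eqref{crude}, replacing each $\bar E_u$ by its local version causes a negligible error. By \eqref{alg} and \eqref{window}, $\|\bar E_u^2\|_{h,p/2}\preceq\delta^2$. Lemma \ref{lin} now shows that the first term of \eqref{duh} is $g\cP+\tO(\delta^2)$ and that the integral is $\tO(\delta^2)$. After rescaling, the same argument applies to any final time $u\in[u_0,1]$, since $(s/u)^{1/8}\le g$. It gives
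\begin{equation}\label{first}
\|\bar E_u-gu\,\pi_h\cB\pi_h\|_{h,p/2}\preceq\delta^2,\qquad u\in[u_0,1].
\end{equation}

In the variable $z=|k|^2$, the trace of the spectral measure of $b$ is $\frac12z^{-\gamma}\dif z$. In each integral below, the mollification in $\beta$ causes an error $O(g)$. We have $\cP\id=\pi\beta$, and
$$\tfrac12\int_0^\infty z^{-\gamma}(1+z)^{-2}\dif z=\tfrac12+O(\gamma).$$
So \eqref{first} and \eqref{alg} give \eqref{mean}.

Next, $\cP^2\sq=\pi\cB\pi^2(2\,\id\cdot\beta)$. The operator $\partial_j\pi^2$ sends $x_le^{ik\cdot x}$ to a function whose value at $0$ is $\partial_{k_l}(k_j(1+|k|^2)^{-2})$. Since $\Sigma(k)k=\wp k$, we obtain
$$
\E\cP^2\sq(0)=\int_0^\infty\Big(\frac1{(1+z)^2}-\frac{4\wp z}{(1+z)^3}\Big)\frac{\dif z}{z^\gamma}+O(g)=1-2\wp+O(\gamma+g).
$$
Also $E^2=g^2\cP^2+\tO(\delta^3)$ by \eqref{first}. So \eqref{exact} gives \eqref{Dflow}.

(ii) \emph{Second order.} For $u\ge u_0$, insert \eqref{first} into \eqref{duh}. By \eqref{crude}, the error is $\tO(g^{-1/2}\delta^3)$ in $\|\cdot\|_{1,p/4}$. Since $S_h\pi_h=\pi$, the main term is $g^2\cP_2$, where
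$$\cP_2:=\pi\cB G\cB\pi,\qquad G:=\int_{u_0}^1\pi_h^2\,\dif u=\pi-u_0\pi_{\sqrt{u_0}} .$$
For $u<u_0$, apply Lemma \ref{lin} to $\bar E_u^2-\E\bar E_u^2$, for which $\mathsf a=0$, and separately to $\E\bar E_u^2$. The first kernel gives a multiple of $\cP$, with an error $\tO(u_0^{1/8}\delta^2)$. Altogether,
\begin{equation}\label{second}
\|E-g_1\cP-J-g^2\cP_2\|_{1,p/4}\preceq g^{1/32}\delta^2 .
\end{equation}
Here $g_1=g+\tO(\delta^2)$, and $J$ is a deterministic radial convolution with exponential tails, $J1=0$ and $|J|_{1,0}\preceq\delta^2$. Comparing with \eqref{first} gives $g^2\|\cP_2\|_{1,p/4}\preceq\delta^2$. All the kernels in \eqref{second} are quasi-local.

Now expand $\Lambda(E^2\id)$. We have $\Lambda(\cP^2\id)=0$, since $\cP^2\id$ is even in $b$. Also $J\id=0$, and $\Lambda(J\cP\id)=0$ by \eqref{conv}. So \eqref{alg} and \eqref{conv} yield
$$
\Lambda(E^2\id)=g^3\Lambda\big(\cB\pi^2\cB G\beta+\cB G\cB\pi^2\beta\big)+\tO(g^{1/32}\delta^3).
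$$
By \eqref{resp}, we evaluate the main term by replacing one of the three factors $\beta$ by a constant $e$ and taking the expectation. Replacing the first or the last factor produces the gradient of a constant. Replacing the middle one gives, for each of the two summands,
$$
\E\big[\beta\cdot\nabla(e\cdot\nabla)G\pi^2\beta\big]=-\frac{\wp\,e}{2d}\int_0^\infty\frac{z^{1-\gamma}}{(1+z)^2}\Big(\frac1{1+z}-\frac{u_0}{1+u_0z}\Big)\dif z+O(g)|e| .
$$
The integral equals $\frac12+O(\gamma+\sqrt{u_0})$. Since $\frac1{32}-3\kappa>\frac1{100}$, \eqref{exact} gives
$$(\log\mu)'=-\frac{g^2}{2d}\big(\wp+O(\gamma+g^{1/100})\big).$$
Finally $g=\mu t^{\gamma/2}D^{\gamma/2-1}$, and \eqref{gflow} follows.
\end{proof}

\begin{corollary}\label{all}
There is $\eps_0>0$ such that, if $\lambda+\sqrt\gamma\le\eps_0$, then $(\bH_T)$ holds for every $T$. For $1\le t\le\lambda^{-17}$,
\begin{equation}\label{early}
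D(t)=1+O(\lambda^{1/2}),\qquad g(t)=\lambda t^{\gamma/2}(1+O(\lambda^{1/2})).
\end{equation}
For $t\ge\lambda^{-17}$, formulas \eqref{Dflow}--\eqref{mean} hold.
\end{corollary}
\begin{proof}
Let $T_*\ge T_0$ be the supremum of the $T$ for which $(\bH_T)$ holds, and let $t<T_*$. By Lemmas \ref{init} and \ref{slow},
$$\tfrac12\lambda t^{-1/100}\le g(t)\le2\lambda t^{1/100}.$$
Integrating \eqref{exact} therefore gives \eqref{early} for $t\le\lambda^{-17}$. For later $t$, Theorem \ref{flow} applies. Since $\wp<1$, \eqref{gflow} shows that $g$ decreases whenever $g^2\ge C\gamma$. Hence on $[1,T_*)$,
\begin{equation}\label{gmax}
g\le\max\{2\lambda^{9/10},C\sqrt\gamma\}\le\tfrac12\sqrt\eps .
\end{equation}

Suppose $T_*<\infty$. The functions $r$ and $g$ are continuous, with $r(T_*)>\frac12$ and $g(T_*)>0$. By \eqref{res}, $t\mapsto R_t$ is Lipschitz in total variation, uniformly in the environment. So $(\bI_t)$ at a time just below $T_*$, which holds by Theorem \ref{stab}, gives the same bounds up to constant factors in a neighborhood of $T_*$. Since $g^{\iota/6}$ is small and $\ell$ is large, $(\bH_T)$ holds for some $T>T_*$. This is a contradiction.
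\end{proof}

\section{Main results and proofs}

\subsection{Statement of main results}
Recall that $d\ge3$ and $\wp\in(0,1)$, that $\theta$ is given by \eqref{theta}, and that $X^n$ solves \eqref{SDE}. We take $X^n_0=0$.

\begin{theorem}\label{T1}
There are $\gamma_0,C>0$ with the following property. Let $\gamma\in(0,\gamma_0]$ and $\lambda>0$, and put
$$\theta_\pm:=\theta\pm C\gamma^{1/200},\qquad\Theta(t):=1+\frac{1-\wp}{d\gamma}\lambda^2t^\gamma .$$
Then there is $n_0=n_0(\gamma,\lambda)$ such that the following hold for $n\ge n_0$.
\begin{enumerate}[(i)]
\item For all $t\ge n^{-2}$,
$$d\,t\,\Theta(t)^{\theta_-/2}\le\E\bE_0|X^n_t|^2\le3d\,t\,\Theta(t)^{\theta_+/2}.$$
\item For almost every $b$, $\bP_0$-almost surely,
$$
\frac12+\frac{\gamma\theta_-}4\le\liminf_{t\to\infty}\frac{\log\sup_{s\le t}|X^n_s|}{\log t}\le\limsup_{t\to\infty}\frac{\log\sup_{s\le t}|X^n_s|}{\log t}\le\frac12+\frac{\gamma\theta_+}4 .
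$$
\item The environment does not average out: for all large $t$,
$$\frac{\E|\bE_0X^n_{\zeta_t}|^2}{\E\bE_0|X^n_{\zeta_t}|^2}=\frac{\gamma}{4(1-\wp)}\big(1+O(\gamma^{1/200})\big).$$
\end{enumerate}
Moreover, the annealed laws of $X^n$ are tight. Every limit point as $n\to\infty$ satisfies the bounds in {\rm(i)} for all $t>0$, and those in {\rm(ii)} almost surely.
\end{theorem}

For fixed $\wp$ and small $\gamma$, the motion is thus superdiffusive by a power of $t$ if $\wp<\frac12$, and subdiffusive by a power of $t$ if $\wp>\frac12$.

\begin{theorem}\label{T2}
Let $\gamma=0$. There is $\lambda_0>0$ such that for every $\lambda\in(0,\lambda_0]$ there is a deterministic $\sigma\in(0,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item As $t\to\infty$, $\ \E\bE_0|X^1_t|^2\sim d\sigma^2\,t(\log t)^{\theta/2}$.
\item For almost every $b$, the process $t^{-1/2}(\log t)^{-\theta/4}X^1_{t\,\cdot}$ converges in law under $\bP_0$ to $\sigma B$ as $t\to\infty$.
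\item As $n\to\infty$, the quenched law of $(2\log n)^{-\theta/4}X^n$ converges in $\P$-probability to the law of $\sigma B$.
\end{enumerate}
\end{theorem}

\begin{remark}
A drift with independent components corresponds to $\wp=1/d$. Then $\theta=\frac{d-2}{d-1}$, and the motion is superdiffusive. At $\wp=0$ formula \eqref{theta} gives $\theta=1$, in agreement with \cite{ABK1,ABK2}.
\end{remark}

\begin{remark}
Theorem \ref{T1} determines the exponent to first order in $\gamma$. For $\gamma>0$ we do not prove that the two limits in (ii) coincide, that the large-scale limit is unique, or that the limit point as $n\to\infty$ is unique. The condition $d\ge3$ is used in Lemmas \ref{chaos}, \ref{cost} and \ref{occ}.
\end{remark}

\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}
First let $n=1$ and $\eps\le\eps_0$. Corollary \ref{all} and Lemmas \ref{loc} and \ref{occ} give, for $t,R\ge1$,
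\begin{equation}\label{two}
\E\bP_0\Big(\sup_{s\le t}|X_s|>Rr(t)\Big)\le Ce^{-R^c},\qquad\E\bP_0\Big(\sup_{s\le Rt}|X_s|<r(t)\Big)\le\frac CR .
\end{equation}
The first bound makes $|X_t|^2/r(t)^2$ uniformly integrable. By \eqref{BM}, it follows that
\begin{equation}\label{msd}
\E\bE_0|X_t|^2=(2d+o(1))\,tD(t)\quad\text{as }\eps\to0,\text{ uniformly in }t\ge1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
By self-similarity, $X_t:=nX^n_{t/n^2}$ solves \eqref{SDE} with mollification parameter $1$ and amplitude $\lambda_n:=\lambda n^{-\gamma}$, in an environment with the law of $b$. For small $\gamma$ and large $n$, Corollary \ref{all} applies to $X$. By \eqref{gmax}, $g^2\le C\gamma$ for all $t\ge1$ if $n$ is large. So for $t\ge\lambda_n^{-17}$, \eqref{gflow} becomes
$$(g^{-2})'=-\gamma g^{-2}+\frac{1-\wp}d+O(\gamma^{1/200}).$$
We solve this equation with the initial value from \eqref{early}. Since $\lambda_n^{2-17\gamma}/\gamma\to0$ as $n\to\infty$, we obtain for large $n$
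\begin{equation}\label{gsol}
g(t)^{-2}=\big(1+O(\gamma^{1/200})\big)\Big(\lambda_n^{-2}t^{-\gamma}+\frac{1-\wp}{d\gamma}\Big).
\end{equation}
Put $\Theta_n(t):=\Theta(t/n^2)$. Then $(\log\Theta_n)'$ is $\frac{1-\wp}d$ divided by the last bracket in \eqref{gsol}. Hence \eqref{Dflow} reads
$$(\log D)'=\big(\tfrac\theta2+O(\gamma^{1/200})\big)(\log\Theta_n)' .$$
On $[1,\lambda_n^{-17}]$ both $D$ and $\Theta_n$ tend uniformly to $1$. So for large $n$,
\begin{equation}\label{Dsol}
\tfrac9{10}\Theta_n(t)^{\theta_-/2}\le D(t)\le\tfrac{11}{10}\Theta_n(t)^{\theta_+/2},\qquad t\ge1 .
\end{equation}
Now (i) follows from \eqref{msd}, and (iii) follows from \eqref{mean} and \eqref{gsol}. For (ii), apply \eqref{two} with $t=2^k$ and with $R$ a large fixed power of $k$. Then use \eqref{Dsol}, the Borel--Cantelli lemma and the monotonicity of $\sup_{s\le t}|X_s|$.

Return to the original units. By \eqref{Dsol}, the length associated with a small time $t\ge n^{-2}$ is at most $2\sqrt t$. For fixed $0<a<M$, Lemma \ref{loc} therefore gives
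$$\lim_{t\to0}\limsup_{n\to\infty}\E\sup_{|x|\le M}\bP_x\big(X^n\text{ leaves }B(x,a)\text{ before time }t\big)=0 .$$
Together with the first bound in \eqref{two}, this verifies Aldous' criterion, so the annealed laws are tight. The bounds in (i) pass to limit points by uniform integrability. In \eqref{two} we may replace $r(t)$ by its bounds from \eqref{Dsol}, which in the original units do not depend on $n$. The two events are open, so these estimates hold for every limit point. They imply (ii) as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For $\gamma=0$, \eqref{gflow} gives $(g^{-2})'=\frac{1-\wp}d+O(g^{1/100})$. Thus $g\to0$, and
$$g(t)^2\sim\frac d{(1-\wp)\log t}.$$
By \eqref{Dflow} and \eqref{gflow}, $(\log(Dg^\theta))'=O(g^{2+1/100})$, which is integrable with respect to $\dif t/t$. Hence $Dg^\theta$ has a finite positive limit. So $2D(t)\sim\sigma^2(\log t)^{\theta/2}$ for some $\sigma\in(0,\infty)$.

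Let $t=2^k$ and $x\in\mathbb Q^d$. In the units of $t$, Corollary \ref{all} gives
$$\P(|E|_{1,x}>g^{1/2})\le g^{p/3},$$
and this is summable in $k$. So almost surely the rescaled resolvents converge to $\pi$ in the sense of Lemma \ref{weak}. That lemma shows that $r(t)^{-1}X^1_{t\,\cdot}$ converges in law to $\sqrt2B$ along $t=2^k$. Since $D$ is slowly varying, the convergence extends to all $t$ by Brownian scaling. This proves (ii). Assertion (i) follows from (ii) and the uniform integrability provided by \eqref{two}. Finally, the quenched laws of $X^n$ and of $n^{-1}X^1_{n^2\,\cdot}$ have the same distribution under $\P$, so (iii) follows from (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABK1} Armstrong S., Bou-Rabee A. and Kuusi T.: Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

\bibitem{ABK2} Armstrong S., Bou-Rabee A. and Kuusi T.: Superdiffusion and anomalous regularization in self-similar random incompressible flows. arXiv:2601.22142.

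\bibitem{ABK3} Armstrong S., Bou-Rabee A. and Kuusi T.: Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335.

\bibitem{BCGL} Bouchaud J.-P., Comtet A., Georges A. and Le Doussal P.: Anomalous diffusion in random media of any dimensionality. {\it J. Physique} {\bf 48} (1987), 1445--1450.

\bibitem{BG} Bouchaud J.-P. and Georges A.: Anomalous diffusion in disordered media: statistical mechanisms, models and physical applications. {\it Phys. Rep.} {\bf 195} (1990), 127--293.

\bibitem{BK} Bricmont J. and Kupiainen A.: Random walks in asymmetric random environments. {\it Comm. Math. Phys.} {\bf 142} (1991), 345--420.

\bibitem{CC} Cannizzaro G. and Chouk K.: Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. {\it Ann. Probab.} {\bf 46} (2018), 1710--1763.

\bibitem{CHT} Cannizzaro G., Haunschmid-Sibitz L. and Toninelli F.: $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. {\it Ann. Probab.} {\bf 50} (2022), 2475--2498.

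\bibitem{CMOW} Chatzigeorgiou G., Morfe P., Otto F. and Wang L.: The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.

\bibitem{CDP} Chen W.-K., Dafnis N. and Paouris G.: Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. {\it Adv. Math.} {\bf 280} (2015), 643--689.

\bibitem{CHZ} Chen Z., Hao Z. and Zhang X.: Well-posedness for SDEs with logarithmical critical distributional drifts. arXiv:2609.02022.

\bibitem{DD} Delarue F. and Diel R.: Rough paths and 1d SDE with a time dependent distributional drift: application to polymers. {\it Probab. Theory Relat. Fields} {\bf 165} (2016), 1--63.

\bibitem{EK} Ethier S.N. and Kurtz T.G.: {\it Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{FIR} Flandoli F., Issoglio E. and Russo F.: Multidimensional stochastic differential equations with distributional drift. {\it Trans. Amer. Math. Soc.} {\bf 369} (2017), 1665--1688.

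\bibitem{GP} Gr\"afner L. and Perkowski N.: Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift. arXiv:2407.09046.

\bibitem{HK} Honkonen J. and Karjalainen E.: Diffusion in a random medium with long-range correlations. {\it J. Phys. A} {\bf 21} (1988), 4217--4234.

\bibitem{J} Janson S.: {\it Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{SZ} Sznitman A.-S. and Zeitouni O.: An invariance principle for isotropic diffusions in random environment. {\it Invent. Math.} {\bf 164} (2006), 455--567.

\bibitem{Tr} Triebel H.: {\it Theory of Function Spaces}. Birkh\"auser, 1983.

\bibitem{ZZ} Zhang X. and Zhao G.: Heat kernel and ergodicity of SDEs with distributional drifts. arXiv:1710.10537.

\end{thebibliography}
\end{document}
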